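# Tight Communication Bounds for Distributed Graph Clustering and Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose the edges of an $n$-vertex graph are spread over $s$ sites. Chen, Sun, Woodruff and Zhang showed that clustering the graph over point-to-point channels takes $\tilde O(sn)$ bits and requires $\Omega(sn)$ bits. We prove that the complexity is $\Theta(sn\log n)$ for every $s\ge 2$. The lower bound holds already for two clusters, a polynomially large spectral gap, and approximate recovery. It follows from a tight bound of $\Theta(sn\log n)$ for deciding connectivity with constant error and any number of rounds. The case $s=2$ settles the randomized two-party complexity of connectivity, a question going back to Babai, Frankl and Simon. We also determine the complexity of connectivity for simple graphs, which is $\Theta(sn\log(en/s))$ for $2\le s\le n$, and in the blackboard model, where it is $\Theta(n\log n+s)$.

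## 1 Introduction

Graph clustering asks for a partition of the vertices into well-connected groups with little weight between them. When the edges are stored at different sites, a basic cost of this task is the number of bits the sites exchange. Two models are standard. In the *message passing model*, each site has a private channel to a coordinator. In the *blackboard model*, every message is seen by everyone.

Chen, Sun, Woodruff and Zhang [CSWZ16] determined the cost of clustering up to polylogarithmic factors: about $sn$ in the first model and $n+s$ in the second. In their message passing protocol each site sends $O(n)$ edges, and an edge takes $\Theta(\log n)$ bits to name. Their lower bound is $\Omega(sn)$. This leaves open whether interaction and randomness can save the logarithm.

The same gap occurs for the simplest clustering question, whether the graph is connected, and there it has been open even for two parties. Sending a spanning forest costs $O(n\log n)$ bits. The best lower bound for general constant-error protocols has been $\Omega(n)$, by the reduction from set disjointness in [BFS86]. A recent account is in [Zha26].

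### 1.1 Our contributions

We show that the logarithm cannot be saved. The following bounds are for randomized protocols with error $1/3$ and no limit on the number of rounds.

| Problem | Model | Earlier lower bound | This paper |
|---|---|---|---|
| Clustering, $2\le k\le n/4$ clusters | message passing, $s\ge2$ | $\Omega(sn)$ | $\Theta(sn\log n)$ |
| Connectivity | two parties | $\Omega(n)$ | $\Theta(n\log n)$ |
| Connectivity, parallel edges allowed | message passing, $s\ge2$ | $\Omega(sn)$ | $\Theta(sn\log n)$ |
| Connectivity, simple graphs | message passing, $2\le s\le n$ | $\Omega(sn)$ | $\Theta(sn\log(en/s))$ |
| Connectivity | blackboard | $\Omega(n+s)$ | $\Theta(n\log n+s)$ |
| Clustering | blackboard | $\Omega(n+s)$ | $\Omega(n\log n+s)$ |

In particular, the message passing protocol of [CSWZ16] is optimal up to a constant factor, both for clustering and for constructing a constant-accuracy spectral sparsifier.

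The results have two limits. For clustering in the blackboard model, a polylogarithmic gap to the upper bound of [CSWZ16] remains. Also, our hard instances satisfy the spectral gap assumption of [CSWZ16], but their clusters need not have constant expansion, as the clusters in that paper's $\Omega(sn)$ bound do.

The proof colours the vertices with $q=n^{\Omega(1)}$ colours and hides a few bichromatic edges among many monochromatic ones. On the colours, the hidden edges form a tree or a forest with two components. We show that a cheap protocol overlooks an additional hidden edge with probability at least a small inverse power of $q$, and that such oversights are nearly independent. Adding an edge to a random tree creates a cycle of length about $\sqrt q$, and any edge of this cycle could be the added one. A second moment argument shows that the protocol must then often overlook two cycle edges at once. Deleting both disconnects the graph, so the protocol errs.

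### 1.2 Related work

For two-party connectivity, Hajnal, Maass and Turán [HMT88] proved the deterministic bound $\Theta(n\log n)$. Raz and Spieker [RS95] proved a nondeterministic bound of $\Omega(n\log\log n)$. Randomized $\Omega(n\log n)$ bounds were shown for one round [SW15] and two rounds [RRV26].

The closest work is by Z. Zhang [Zha26], who proved the optimal nondeterministic bound. That paper also proves randomized bounds of $\Omega(n\log\min(1/\varepsilon,n))$ for error $\varepsilon$ and $\Omega((n/r)\log n)$ for $r$ rounds. With constant error and unrestricted rounds, these give $\Omega(n)$.

For $s$ sites, connectivity lower bounds of $\tilde\Omega(sn)$ appear in [PVZ16, WZ13]. The $\Omega(sn)$ bound of [CSWZ16] uses the disjointness bound of [BEOPV13]. Later papers treat dynamic graphs [ZZLHB19], duplicated edges [Zhu23], and geometric clustering [CWWZ26].

Several ideas below come from earlier work.

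- Gu, Li and Xu [GLX25] compared a uniform spanning tree with such a tree minus a balanced edge, to prove a noisy query lower bound for connectivity.
- Conditioning to make the inputs independent, and then cutting and pasting, comes from the disjointness proofs [Raz92, BJKS04].
- Revealing random coordinates to remove correlations is the pinning method [Mon08, RT12].
- Reducing to a single site follows [PVZ16].
- Our use of a third input distribution, on which no correctness is required, resembles the "joker" distribution of [CR12].

## 2 Preliminaries

Throughout, $n$ is sufficiently large. For a weighted graph $G=(V,E,w)$, let $\operatorname{vol}(S)$ be the total weighted degree of $S\subseteq V$. The conductance of $S$ is $\phi(S)=w(S,V\setminus S)/\operatorname{vol}(S)$.

### 2.1 Graph Laplacian

Let $L_G$ be the Laplacian and $D_G$ the degree matrix. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $D_G^{-1/2}L_GD_G^{-1/2}$. Define
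$$\rho(k)=\min_{\text{partitions }S_1,\dots,S_k}\ \max_i\phi(S_i),\qquad \Upsilon=\lambda_{k+1}/\rho(k).$$
A partition attaining $\rho(k)$ is *optimal*. If $G$ has exactly $k$ components, then $\Upsilon=\infty$.

We use the standard bound $\lambda_2\ge 1/(n\operatorname{vol}(V))$ for connected graphs with all weights at least $1$.

### 2.2 Spectral sparsification

A reweighted subgraph $H$ of $G$ is a $(1+\varepsilon)$-spectral sparsifier if $(1-\varepsilon)L_G\preceq L_H\preceq(1+\varepsilon)L_G$. Every graph has one with $O(n/\varepsilon^2)$ edges [BSS12].

### 2.3 Models of computation

Each site holds a weighted graph on $V$, and $G$ is the sum of these graphs. Thus different sites may hold parallel edges. The input is *simple* if the sites hold disjoint sets of unweighted edges.

In the message passing model, the coordinator sends messages to sites of its choice, receives their replies, and produces the output. Messages are self-delimiting. As usual there is no global clock: a reply depends only on the site's input, the random coins, and the history of its own channel. In the blackboard model all messages are public, and the messages so far determine who speaks next.

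The cost of a protocol is the worst-case total number of bits. Our lower bounds allow public coins.

### 2.4 Information complexity

Entropy and mutual information are measured in nats. For a deterministic message passing protocol, let $\Pi_j$ be the transcript of channel $j$. We use four standard facts.

1. The event $\Pi_j=\pi$ is the intersection of an event determined by the input of site $j$ and an event determined by the other inputs. Moreover, $\Pi_j$ and the other inputs determine the whole execution.
2. $H(\Pi_j)\le 2\,\mathbb E|\Pi_j|+1$.
3. If $A$ and $D$ are independent given $C$, then $I(A;B\mid C)\le I(A;B\mid C,D)$.
4. Pinsker's inequality gives $\mathbb E\,\|\mathrm{law}(B\mid A,C)-\mathrm{law}(B\mid C)\|_1\le\sqrt{2I(A;B\mid C)}$.

We write $|\theta|$ for the total mass of a measure $\theta$.

## 3 Distributed graph clustering

The problem $\mathsf{Cluster}(k,\Upsilon_0)$ is the following. The input graph has no isolated vertices and satisfies $\Upsilon\ge\Upsilon_0$. The output is a partition $A_1,\dots,A_k$ such that, for some optimal partition $S_1,\dots,S_k$,
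$$\operatorname{vol}(A_i\triangle S_i)\le\tfrac13\operatorname{vol}(S_i)\qquad\text{for all }i.$$

### 3.1 The message passing model

We start with the protocol of Chen et al. and count its bits. Each site sends a $1.1$-spectral sparsifier of its graph, and the coordinator runs spectral clustering on the sum.

**Theorem 3.1** ([CSWZ16, Theorem 3.2], using [PSZ15]). *There is a constant $C_0$ such that, if $\Upsilon\ge C_0k^3$, this protocol outputs a partition with*
$$\operatorname{vol}(A_i\triangle S_i)=O(k^3/\Upsilon)\operatorname{vol}(S_i)\quad\text{for all }i,$$
*and in particular solves $\mathsf{Cluster}(k,C_0k^3)$. If the weights lie in $[n^{-b},n^b]$ for a constant $b$, it can be implemented with $O(sn\log n)$ bits.*

*Proof.* The guarantee is the cited theorem, so only the cost needs checking. A site computes a $1.05$-sparsifier with $O(n)$ edges, each of weight at most $2n^{b+1}$. It rounds the weights to multiples of $n^{-b-10}$.

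The rounding error has norm at most $2n^{-b-9}$ and vanishes on the kernel of the site's Laplacian. The nonzero eigenvalues of that Laplacian are at least $n^{-b-2}$. So the result is a $1.1$-sparsifier with $O(\log n)$ bits per edge. ∎

We now introduce the hard input distributions. Let $q$ and $N$ be even, let $m=q^2$, and let $p\ge1$.

**Blocks.** A *block* consists of two sets $L,R$ of $m$ vertices each. A *colouring* $y$ gives each of $q$ colours to exactly $q$ vertices of $L$ and $q$ vertices of $R$. A *matching* is a bijection $x:L\to R$.

The pair $(x,y)$ is *plain* if every edge of $x$ is monochromatic. It is *crossing* if exactly two edges are not. These two edges then join the same two colours $\{\alpha,\beta\}$, which we call the *type* of the pair.

Let $\mu$ and $\nu$ be the uniform distributions on plain and crossing pairs, and let $\mu_0$ and $\nu_0$ be their point masses. Each colouring has $(q!)^q$ plain matchings and $q^2(q!)^q$ crossing matchings of each type. Hence the colouring is uniform under both distributions, and
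$$\mu_0/\nu_0=\tbinom q2q^2\le m^2/2.\tag{1}$$

**The graph.** The vertices are $q$ hubs $h_1,\dots,h_q$ and sets $L_i,R_i$ of size $m$, for $i\in\mathbb Z_N$. Colour each of these sets independently and uniformly, using each colour $q$ times. Call the result $Y$.

Site $0$ holds the edges joining each vertex to the hub of its colour. Each site $j\in[p]$ has $N$ *slots*, and in slot $i$ it holds a matching from $L_i$ to $R_{i+j}$. The $N$ blocks of any one site are disjoint, so their colourings are independent.

A *pattern* $\Gamma$ is a loopless multigraph on $[q]$ with at most $q$ edges. It generates the matchings as follows.

1. Each edge of $\Gamma$ is placed at an independent uniform site in $[p]$.
2. The edges placed at a site receive distinct uniformly random slots.
3. The slot of an edge $\{\alpha,\beta\}$ receives a uniform crossing matching of that type. Every other slot receives a uniform plain matching.

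A *link* is a triple (site, slot, crossing matching). The components of the input graph correspond to those of $\Gamma$. The input is simple if $p\le N$.

**The patterns.** Let $\mathcal T$ be the uniform distribution on spanning trees of $[q]$. For a spanning forest $F$ with two components, let $S_F$ be a smaller component. Let $\mathcal F$ give $F$ probability $|S_F|^2/Z_{\mathcal F}$, where $Z_{\mathcal F}=\sum_F|S_F|^2$.

**Lemma 3.2.**

1. *$Z_{\mathcal F}\le4q^{q-3/2}$, and $\Pr_{\mathcal F}[|S_F|\le\gamma q]=O(\sqrt\gamma)$ uniformly in $q$ and $\gamma>0$.*
2. *Add a uniform pair of colours to $T\sim\mathcal T$, and let $\ell\ge2$ be the length of the resulting cycle. Then $\mathbb E[1/\ell]\le2/\sqrt q$.*

*Proof.* (1) By Cayley's formula, the forests with $|S_F|=d\le q/2$ contribute $\binom qd d^d(q-d)^{q-d-2}$ to $Z_{\mathcal F}$, or half of this when $d=q/2$. By Stirling's formula, the contribution is $\Theta(q^{q-2}/\sqrt d)$ and is at most $4q^{q-2}/\sqrt{\pi d}$. Summing over $d$ gives both claims.

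(2) A given path on $l$ vertices lies in $lq^{q-l-1}$ spanning trees. Hence $\Pr[\ell=l]=\frac lq\prod_{i=2}^{l-1}(1-i/q)$, and
$$\mathbb E[1/\ell]\le\frac1q\sum_{d\ge0}e^{-d^2/(2q)}\le\frac{1+\sqrt{\pi q/2}}q\le\frac2{\sqrt q}.\qquad∎$$

The next theorem is the main technical result. It is proved in Section 4.

**Theorem 3.3.** *Let $q$ be larger than an absolute constant, let $N\ge q^{10}$, and suppose that $p\le q^{1/8}$ or $p\ge q^3$. Consider a deterministic protocol in which the coordinator knows $Y$. Suppose it rejects with probability $\delta_{\mathcal T}$ when $\Gamma\sim\mathcal T$ and accepts with probability $\delta_{\mathcal F}$ when $\Gamma\sim\mathcal F$. If $\delta_{\mathcal T}+\delta_{\mathcal F}\le1/200$, then its cost is at least $10^{-4}\,pNq^2\ln q$.*

**Theorem 3.4.** *In the message passing model, the randomized communication complexity of connectivity is $\Theta(sn\log n)$ for every $s\ge2$. For simple inputs and $2\le s\le n$, it is $\Theta(sn\log(en/s))$. In the two-party model it is $\Theta(n\log n)$, also for simple inputs.*

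*Proof.* **Lower bounds.** Put $p=s-1$. Put $D=n^{1/13}$ in the general case and $D=(n/s)^{1/13}$ in the simple case. Assume first that $D$ exceeds a large constant. Choose $q$ as follows.

- If $p\le(D/2)^{1/8}$, let $q$ be the largest even integer at most $D$. Then $p\le q^{1/8}$.
- Otherwise let $q$ be the largest even integer at most $(D/2)^{1/24}$. Then $p\ge q^3$.

Let $N$ be the largest even integer with $2Nq^2+q\le n$, and let site $0$ attach any unused vertices to $h_1$. Then $N\ge n/(3q^2)\ge q^{10}$. In the simple case we also have $N\ge s$.

Reduce the error to $1/400$ by repetition and fix the coins. Theorem 3.3 then gives the bound $\Omega(sn\log D)$. For $s=2$ this is a two-party bound, since the coordinator knows the input of site $0$.

If $n/s$ is too small for this argument, use only $\lfloor n/C_1\rfloor$ of the sites, for a large constant $C_1$. This gives $\Omega(n^2)$, as required.

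**Upper bounds.** Sending a spanning forest from each site costs $O(sn\log n)$. It remains to treat simple inputs with $\sqrt n<s\le n$.

The sites first send each edge independently with probability $n^{-1/2}$. Call the components of this sample *parts*. In expectation at most $n^{3/2}$ edges are sent, and at most $n^{3/2}$ edges of $G$ join different parts [KKT95]. For the second claim, expose the edges one at a time. An edge joining two current components is sampled with probability $n^{-1/2}$, and fewer than $n$ such edges can be sampled.

Next, each site uses $n$ bits to announce which vertices its edges touch. The coordinator replies with the parts of those vertices. It ranks the parts by decreasing size, so a part of size $d$ has rank at most $n/d$ and can be named in $O(\log(en/d))$ bits. Finally, the sites send all edges that join different parts.

A vertex in a part of size $d$ is touched by at most $\min(s,d)$ sites through edges inside its part. Since $t\ln(en/t)$ increases on $[1,n]$,
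$$\min(s,d)\ln(en/d)\le s\ln(en/s).$$
Each edge between parts causes $O(\log n)$ further bits. The expected cost is therefore $O(sn\log(en/s)+n^{3/2}\log n)=O(sn\log(en/s))$. Markov's inequality turns this into a worst-case bound with small constant error. ∎

**Theorem 3.5.** *Fix a constant $a\ge4$. Let $s\ge2$, $2\le k\le n/4$ and $C_0k^3\le\Upsilon_0\le n^a$. For weights in $[n^{-a-2},n^{a+2}]$, the randomized communication complexity of $\mathsf{Cluster}(k,\Upsilon_0)$ in the message passing model is $\Theta(sn\log n)$.*

*Proof.* The upper bound is Theorem 3.1. For the lower bound, let $G$ be the hard instance from Theorem 3.4 on $n-2k$ vertices. Note that $\operatorname{vol}(G)\le2sn$.

A *heavy edge* consists of one parallel edge of weight $n^3$ at each site, so its total weight is $W=sn^3$. Given colours $\alpha\ne\beta$, form $G'$ from $G$ by adding:

- a heavy edge from $h_\alpha$ to a new vertex, and a heavy edge from $h_\beta$ to another new vertex;
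- $k-1$ disjoint heavy edges on new vertices;
- a *light edge* of weight $\omega=n^{-a-2}$ from $h_\beta$ to an endpoint of one of these $k-1$ edges.

Suppose $G$ is connected. Without the light edge, $G'$ has $k$ components, and each has conductance at most $\omega/(2W)$ in $G'$. Any other $k$-partition cuts an edge of weight at least $1$, so it has a part of conductance at least $1/(nW)$. These components therefore form the unique optimal partition.

Each component has volume at most $5W$, so without the light edge $\lambda_{k+1}\ge1/(5nW)$. Adding that edge increases the Laplacian and at most doubles the degrees. Thus $\lambda_{k+1}\ge1/(10nW)$ and $\Upsilon\ge1/(5n\omega)\ge n^a$.

Suppose instead that $G$ has two components, which separate $h_\alpha$ from $h_\beta$. Then $G'$ has exactly $k$ components. They form the unique optimal partition, and $\Upsilon=\infty$.

In both cases, every optimal cluster but one has volume less than $3W$. For such a cluster, $A_i\triangle S_i$ has volume less than $W$, so it contains no endpoint of a heavy edge. By elimination, all endpoints of heavy edges are classified correctly. A correct output therefore puts $h_\alpha$ and $h_\beta$ together in the first case and apart in the second.

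Run this test on constantly many random pairs $\alpha,\beta$, taking a majority of repetitions for each pair. Stop any run that exceeds the protocol's cost. Reject if some pair is reported apart.

If $|S_F|\ge\gamma q$, a random pair is separated with probability at least $\gamma$. By Lemma 3.2, suitable constants give $\delta_{\mathcal T}+\delta_{\mathcal F}\le1/200$. Fix the coins and apply Theorem 3.3. ∎

**Remark.** Weights are unnecessary if one asks for the full guarantee of Theorem 3.1. On an unweighted graph with two components, that guarantee forces exact recovery. A proposed cut can be checked for crossing edges with $O(sn)$ bits. So the lower bound $\Omega(sn\log n)$ holds for unweighted graphs and $k=2$. It also holds for computing a cut or spectral sparsifier with any finite multiplicative distortion, because such a sparsifier has the same components as $G$.

### 3.2 The blackboard model

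**Theorem 3.6.** *For $s\ge2$, the randomized communication complexity of connectivity in the blackboard model is $\Theta(n\log n+s)$. The problem of Theorem 3.5 requires $\Omega(n\log n+s)$ bits in this model.*

*Proof.* If only two sites hold edges, a blackboard protocol yields a two-party protocol. The case $s=2$ of the reductions above then gives $\Omega(n\log n)$. The term $\Omega(s)$ is the usual bound for the OR of $s$ bits, since any one site might hold the edge that joins two fixed components.

For the upper bound, the sites speak once each, in order. Each extends the forest on the blackboard as far as its edges allow, and then writes an end marker. Fewer than $n$ edges are written in total. ∎

## 4 The lower bound for the hard distributions

This section proves Theorem 3.3. Fix a deterministic protocol whose coordinator knows $Y$, and put $K=q^{1/4}$. Asymptotic notation refers to $q\to\infty$ and is uniform in $N$ and $p$.

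We compare two experiments. Both begin by drawing $\Gamma$ from $\frac12\mathcal T+\frac12\mathcal F$.

- In experiment $\mathsf P$, the input is generated from $\Gamma$.
- In experiment $\mathsf Q$, we draw a uniform pair $e$ of colours and generate the input from $\Gamma+e$. The link belonging to $e$ is called $\xi$.

In both experiments, $\Lambda$ is the set of links belonging to $\Gamma$.

### 4.1 Insertion schemes

A *view* is a random variable $\tau$ that determines $Y$ and the protocol's output, and that is generated from the input and fresh randomness by a fixed rule. In particular, the rule is not told which link is $\xi$. A measure $\theta$ on links is *spread* if $|\theta|\le1$ and, for each colour, the links whose type contains that colour have mass at most $4/q$.

An *insertion scheme* consists of a view and, for each of its values $\tau$, a function $u_\tau$ on links and a spread measure $\theta_\tau$. They must satisfy
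$$0\le u_\tau\le q^{3/8},\qquad \mathbb E_{\mathsf P}|\theta_\tau|\ge\tfrac78,\tag{2}$$
$$\sum_{\Lambda,\tau,\xi}\big|\,\mathsf Q(\Lambda,\tau,\xi)\,u_\tau(\xi)-\mathsf P(\Lambda,\tau)\,\theta_\tau(\xi)\,\big|\le\eta:=q^{-3/2}.\tag{3}$$
Informally, after reweighting by $u$, a link that is really present looks like one drawn from $\theta_\tau$ after the protocol has finished.

**Lemma 4.1.** *If a protocol has an insertion scheme and $q$ is large, then $\delta_{\mathcal T}+\delta_{\mathcal F}>1/200$.*

*Proof.* Write $\mathsf P_{\mathcal T},\mathsf Q_{\mathcal T},\mathsf P_{\mathcal F},\mathsf Q_{\mathcal F}$ for the experiments conditioned on $\Gamma$ being a tree or a two-component forest. The size of $\Lambda$ determines which case occurs, so (3) holds in each case with error $2\eta$. Let $A$ be the indicator of acceptance.

By (2), $\mathbb E_{\mathsf P_{\mathcal T}}|\theta_\tau|\ge3/4$. Hence
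$$\mathbb E_{\mathsf Q_{\mathcal T}}[A\,u_\tau(\xi)]\ge\tfrac34-\delta_{\mathcal T}-2\eta.\tag{4}$$

Under $\mathsf Q_{\mathcal T}$, the pattern $\Gamma+e$ has a unique cycle. Let $\mathcal C$ be the set of its $\ell$ links, and put $U=\sum_{\zeta\in\mathcal C}u_\tau(\zeta)$. All ways of splitting the pattern into a tree and an extra edge are equally likely. So, given the input and $\tau$, the link $\xi$ is uniform in $\mathcal C$. By Cauchy–Schwarz and Lemma 3.2, under $\mathsf Q_{\mathcal T}$,
$$\big(\mathbb E[A\,u_\tau(\xi)]\big)^2=\Big(\mathbb E\frac{AU}\ell\Big)^2\le\mathbb E\frac1\ell\cdot\mathbb E\frac{AU^2}\ell\le\frac2{\sqrt q}\,\mathbb E[A\,u_\tau(\xi)\,U].\tag{5}$$

Expand $U$ in the last expectation. The term $\zeta=\xi$ contributes at most $q^{3/8}\,\mathbb E\,u_\tau(\xi)\le q^{3/8}(1+2\eta)$.

For the other terms, let $S_\zeta$ be a smaller component of the tree after the edge of $\zeta\in\Lambda$ is deleted. Then $\zeta\in\mathcal C$ exactly when the type of $\xi$ joins $S_\zeta$ to its complement. The links $\xi$ with this property have $\theta_\tau$-mass at most $4|S_\zeta|/q$. The sum of $u_\tau(\zeta)$ over $\Lambda$ is at most $q^{11/8}$. So by (3), the other terms contribute at most $E+2\eta q^{11/8}$, where
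$$E=\mathbb E_{\mathsf P_{\mathcal T}}\Big[A\sum_{\zeta\in\Lambda}u_\tau(\zeta)\,\frac{4|S_\zeta|}q\Big].$$

A tree with a marked edge is the same as a two-component forest $F$ together with a pair joining its components. Regarding the marked link as the added link $\xi$ gives
$$E=\frac4q\binom q2\frac{Z_{\mathcal F}}{q^{q-2}}\ \mathbb E_{\mathsf Q_{\mathcal F}}\Big[A\,u_\tau(\xi)\,\frac{\mathbf 1[\xi\text{ joins the components of }F]}{|S_F|}\Big].$$
The prefactor is at most $8q^{3/2}$ by Lemma 3.2. Applying (3) again and using that $\theta_\tau$ is spread, we get
$$E\le8q^{3/2}\Big(\frac{4\delta_{\mathcal F}}q+2\eta\Big)=32\sqrt q\,\delta_{\mathcal F}+16.$$

Together with (4) and (5), this yields
$$\big(\tfrac34-\delta_{\mathcal T}-o(1)\big)^2\le64\,\delta_{\mathcal F}+o(1)$$
whenever $\delta_{\mathcal T}\le1/200$. If also $\delta_{\mathcal F}\le1/200$, the left side exceeds $0.55$ and the right side is below $0.33$, a contradiction. ∎

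It remains to construct an insertion scheme from a cheap protocol. We treat one block, then one site, and then all sites.

### 4.2 One block

For a distribution $P$ on plain pairs, define
$$\Delta(P)=2m\ln q-H_P(x\mid y)-H_P(y\mid x).$$
We have $H_\mu(x\mid y)=q\ln q!$ and $H_\mu(y\mid x)=\ln m!-q\ln q!$. Since $\ln m!\ge m\ln m-m$,
$$\Delta(\mu)\le m.\tag{6}$$

**Lemma 4.2.** *Let $a(x)$ and $b(y)$ be nonnegative functions with $Z=\mathbb E_\mu[ab]>0$, and let $P=\mu ab/Z$. There is a measure $\kappa$ on crossing pairs with the following properties.*

*(a) $\kappa(x,y)\le K\,\nu(x,y)\,a(x)b(y)/Z$.*

*(b) For each $y$, the measure $\kappa(\cdot,y)$ has mass at most $P(y)$. At most $(4/q)P(y)$ of this mass is on types containing any given colour.*

*(c) For any vectors $\chi_x$ and $\psi_y$, we have $\sum_{x,y}\kappa(x,y)\|\chi_x-\psi_y\|_1\le3\,\mathbb E_P\|\chi_x-\psi_y\|_1$.*

*(d) $|\kappa|\ge1-\big(16\Delta(P)/m+8\big)/\ln q$.*

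*Proof.* Draw $(x,y)\sim P$. Independently draw a uniform ordering $v_1,\dots,v_m$ of $L$ and a uniform $r\in\{m/2+1,\dots,m\}$. Put $J=\{v_1,\dots,v_r\}$, $v=v_r$ and $w=x(v)$. Now resample twice, independently:

- draw $x'$ from $P$, conditioned on $y$ and on the restriction of $x$ to $J\setminus\{v\}$;
- draw $y'$ from $P$, conditioned on $x$ and on the restriction of $y$ to $L\setminus J$.

Each of $(x,y)$, $(x',y)$ and $(x,y')$ has law $P$. Let $f$ be the probability that $x'(v)=w$, and let $g$ be the probability that $y'(v)=y(v)$, both given $(x,y,J,v)$. Call the trial *successful* if
$$f\le\sqrt K/q,\qquad g\le\sqrt K/q,\qquad x'(v)\ne w,\qquad y'(v)\ne y(v).$$
Let $\kappa(x',y')$ be the probability of a successful trial with outcome $(x',y')$.

*The outcome is crossing.* The edges of $x'$ at $J\setminus\{v\}$ are edges of $x$, so they are monochromatic under $y'$. The remaining edges of $x'$ are monochromatic under $y$. On their endpoints, $y'$ differs from $y$ only at $v$ and $w$. So in a successful trial, exactly the two edges of $x'$ at $v$ and $w$ are bichromatic under $y'$. The type is $\{y(v),y'(v)\}$.

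*Proof of (a).* Fix $(x',y')$ and $(J,v)$, and suppose a successful trial with these values is possible. Then $v$ is the left endpoint of one of the two bichromatic edges, and $w$ is the right endpoint of the other. Also $y(v)=y'(x'(v))$.

These data determine $x$ on $J$. They also determine $y$ everywhere except on the endpoints of the edges at $J\setminus\{v\}$. Consequently they determine the set $\mathcal X$ of matchings from which $x'$ is drawn with probability proportional to $a$. They likewise determine the set $\mathcal Y$ of colourings from which $y'$ is drawn with probability proportional to $b$.

Let $\mathcal X_1\subseteq\mathcal X$ consist of the matchings that send $v$ to $w$. Let $\mathcal Y_1\subseteq\mathcal Y$ consist of the colourings that give $v$ the colour $y'(x'(v))$. The plain pairs $(x,y)$ compatible with the data are exactly those of $\mathcal X_1\times\mathcal Y_1$. For all of them,
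$$f=a(\mathcal X_1)/a(\mathcal X),\qquad g=b(\mathcal Y_1)/b(\mathcal Y),$$
where $a$ and $b$ of a set denote sums over it. Given $(J,v)$, the outcome $(x',y')$ therefore has probability
$$\sum_{(x,y)\in\mathcal X_1\times\mathcal Y_1}\frac{\mu_0\,a(x)b(y)}Z\cdot\frac{a(x')}{a(\mathcal X)}\cdot\frac{b(y')}{b(\mathcal Y)}=\frac{\mu_0\,a(x')b(y')}Z\,fg.$$
Success requires $fg\le K/m$. The vertex $v$ is one of the two admissible vertices with probability $2/m$. Now (1) gives (a).

*Proof of (b).* The colouring $y'$ has marginal $P(y')$. Given $(x,y,y',J)$, the vertex $v$ is uniform in $J$, because the resampling of $y'$ does not use $v$. At most $2q$ vertices of $L$ have a given colour under $y$ or $y'$. Since $|J|>m/2$, the vertex $v$ is one of them with probability at most $4/q$.

*Proof of (c).* By the triangle inequality,
$$\|\chi_{x'}-\psi_{y'}\|_1\le\|\chi_{x'}-\psi_y\|_1+\|\chi_x-\psi_y\|_1+\|\chi_x-\psi_{y'}\|_1.$$
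Each of the three pairs on the right has law $P$.

*Proof of (d).* For a fixed ordering and a fixed $r$,
$$\mathbb E\ln(qf)=\ln q-H\big(x(v_r)\mid y,x(v_1),\dots,x(v_{r-1})\big),$$
$$\mathbb E\ln(qg)=\ln q-H\big(y(v_r)\mid x,y(v_{r+1}),\dots,y(v_m)\big).$$
The right sides are nonnegative for every $r\in[m]$, since each variable takes at most $q$ values under its conditioning. By the chain rule, their total over all $r\in[m]$ is $\Delta(P)$. Averaging over our range of $r$ gives
$$\mathbb E\ln(qf)+\mathbb E\ln(qg)\le2\Delta(P)/m.$$

For a probability vector $(h_i)$ with at most $q$ entries, $\sum_{i:\,h_i<1/q}h_i\ln\frac1{qh_i}\le1/e$. So the negative parts of $\ln(qf)$ and $\ln(qg)$ each have mean at most $1/e$. Apply Markov's inequality to the positive parts at the level $\ln\sqrt K=\frac18\ln q$. This gives
$$\Pr\big[\max(f,g)>\sqrt K/q\big]\le\frac{16\Delta(P)/m+6}{\ln q}.$$
Outside this event, the other two conditions for success fail with probability at most $2\sqrt K/q\le2/\ln q$. ∎

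### 4.3 One site

For a site $j$, draw $t$ uniformly from $\{0,\dots,N/2-1\}$. Then draw a uniform sequence of $t$ distinct plain slots of that site. Let $B_j$ be this sequence together with its matchings, and put
$$\tau_j=(Y,\Pi_j,B_j).$$

Let $\Gamma_j$ be the part of the pattern placed at site $j$. Let $\Gamma_{-j}$ be the rest, together with its placement at sites. Write $X_{-j}$ for the inputs of the other sites in $[p]$.

**Lemma 4.3.** *Fix $j$. Consider any distribution of placed patterns with at most $q-1$ edges under which $\Gamma_j$ and $\Gamma_{-j}$ are independent. Let $\mathsf P'$ generate the input from this distribution. Let $\mathsf Q'$ do the same after placing one additional uniform pair at site $j$, with link $\xi$. Let $\Lambda_j$ be the set of links belonging to $\Gamma_j$.*

*Then there are functions $0\le u_{\tau_j}\le K$ and spread measures $\theta_{\tau_j}$ on the links at site $j$ such that*
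$$\sum\big|\,\mathsf Q'(\Lambda_j,X_{-j},\tau_j,\xi)\,u_{\tau_j}(\xi)-\mathsf P'(\Lambda_j,X_{-j},\tau_j)\,\theta_{\tau_j}(\xi)\,\big|\le q^{-3},\tag{7}$$
$$\mathbb E_{\mathsf P'}|\theta_{\tau_j}|\ge1-\frac1{\ln q}\Big(25+\frac{128\,\mathbb E_{\mathsf P'}|\Pi_j|}{Nm}\Big).\tag{8}$$

*Proof.* Write $(X_l,Y_l)$ for the matching and colouring in slot $l$ of site $j$. Write $B$ for the set of slots in $B_j$.

Under $\mathsf P'$, let $\sigma$ be a uniform ordering of the plain slots of site $j$, independent of $t$. Take $\sigma(1),\dots,\sigma(t)$ as the sequence in $B_j$, and put $i=\sigma(t+1)$. Under $\mathsf Q'$, let $i$ be the slot of $\xi$. In both experiments define
$$c_0=\big(B_j,\ i,\ (Y_l)_{l\notin B\cup\{i\}}\big),\qquad c=(c_0,\Pi_j),\qquad z=\big((Y_l)_{l\in B},\ X_{-j}\big).$$
The context $c$ is a function of $(\tau_j,i)$. The tuple $(c,Y_i,z)$ is equivalent to $(\tau_j,i,X_{-j})$.

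**Step 1: factorization.** In both experiments, the slots of $\Lambda_j$, the slots of $B$ and the slot $i$ form a uniform tuple of distinct slots. So $c_0$ has the same law in both. Given $c_0$, the following hold.

- The pair $(X_i,Y_i)$ has law $\mu$ under $\mathsf P'$ and law $\nu$ under $\mathsf Q'$.
- The matchings of site $j$ outside $B\cup\{i\}$, which determine $\Lambda_j$, are independent of $(X_i,Y_i)$. Their law is the same in both experiments.
- Given also $Y_i$, the variable $z$ is independent of the input of site $j$, and its law is the same in both experiments. This uses the independence of $\Gamma_j$ and $\Gamma_{-j}$.

By Fact 1 of Section 2.4, there are nonnegative functions $a_c,b_c$ such that
$$\begin{aligned}\mathsf P'(c,X_i=x,Y_i=y,\Lambda_j,z)&=\mathsf P'(c_0)\,\mu(x,y)\,a_c(x,\Lambda_j)\,b_c(y,z),\\ \mathsf Q'(c,X_i=x,Y_i=y,\Lambda_j,z)&=\mathsf P'(c_0)\,\nu(x,y)\,a_c(x,\Lambda_j)\,b_c(y,z).\end{aligned}\tag{9}$$
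Let $a_c(x)$ and $b_c(y)$ be the sums over $\Lambda_j$ and $z$, and put $Z_c=\mathbb E_\mu[a_cb_c]$. Then $\mathsf P'(c)=\mathsf P'(c_0)Z_c$. Under $\mathsf P'$, the law of $(X_i,Y_i)$ given $c$ is $P_c=\mu a_cb_c/Z_c$.

Let $\kappa_c$ be the measure that Lemma 4.2 gives for $P_c$. For a link $\xi=(j,i,x)$ with $i\notin B$, define
$$u_{\tau_j}(\xi)=\frac{Z_c\,\kappa_c(x,Y_i)}{\nu(x,Y_i)\,a_c(x)\,b_c(Y_i)},\qquad\theta_{\tau_j}(\xi)=\frac1{N-t}\cdot\frac{\kappa_c(x,Y_i)}{P_c(Y_i)}.$$
Set them to zero if $i\in B$, if $Z_c=0$, or if their denominator vanishes. By (a), $u_{\tau_j}\le K$. By (b), $\theta_{\tau_j}$ is spread.

**Step 2: information bounds.** All quantities in this step refer to $\mathsf P'$. By Fact 3 and the chain rule,
$$I(X_i;\Pi_j\mid Y_i,c_0)\le\frac2N\sum_{t<N/2}I\big(X_{\sigma(t+1)};\Pi_j\mid Y,\sigma,X_{\sigma(1)},\dots,X_{\sigma(t)}\big)\le\frac{2H(\Pi_j)}N.$$
Similarly, taking the chain rule in decreasing order of $t$,
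$$I(Y_i;\Pi_j\mid X_i,c_0)\le\frac2N\sum_{t<N/2}I\big(Y_{\sigma(t+1)};\Pi_j\mid(X_l)_{l\in\mathbb Z_N},\sigma,(Y_l)_{l\notin\{\sigma(1),\dots,\sigma(t+1)\}}\big)\le\frac{2H(\Pi_j)}N.$$
These two mutual informations sum to $\mathbb E\,\Delta(P_c)-\Delta(\mu)$. By (6),
$$\mathbb E\,\Delta(P_c)\le m+4H(\Pi_j)/N.\tag{10}$$

We also need that $X_i$ says little about the links. By (9), $z$ is independent of $(X_i,\Lambda_j)$ given $(c,Y_i)$. So conditioning further on $(Y_l)_{l\in B}$ does not change $I(X_i;\Lambda_j\mid c,Y_i)$. Put $V_l=(\sigma(l),X_{\sigma(l)})$. Then
$$I(X_i;\Lambda_j\mid c,Y_i)\le\frac2N\sum_{t<N/2}I(V_{t+1};\Lambda_j\mid Y,\Pi_j,V_1,\dots,V_t)\le\frac{2H(\Lambda_j)}N.$$
The set $\Lambda_j$ has at most $q$ elements, each chosen from at most $N\cdot m!$ possibilities. Hence $H(\Lambda_j)\le q\ln(1+N\cdot m!)$. Since $N\ge q^{10}$,
$$I(X_i;\Lambda_j\mid c,Y_i)=O(q^{-7}\ln q).\tag{11}$$

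**Step 3: comparing the measures.** Under $\mathsf P'$ and given $c$, let $\chi_x$ be the law of $\Lambda_j$ given $X_i=x$, and let $\psi_y$ be its law given $Y_i=y$. By (9), $\chi_x=a_c(x,\cdot)/a_c(x)$, and further conditioning on $Y_i$ does not change this law.

By (9) and the definition of $u$, the reweighted measure $\mathsf Q'u$ gives the point $(c,x,y,\Lambda_j,z)$ the mass
$$\mathsf P'(c)\,\kappa_c(x,y)\,\chi_x(\Lambda_j)\,\frac{b_c(y,z)}{b_c(y)}.$$
Replace $\chi_x$ by $\psi_y$ in this expression. By (c), Fact 4 and (11), the measure changes in $\ell_1$ by at most
$$3\sqrt{2I(X_i;\Lambda_j\mid c,Y_i)}=o(q^{-3}).$$
The new measure has total mass $\mathbb E|\kappa_c|$. Its mass at the same point is
$$\mathsf P'(c,Y_i=y,\Lambda_j,z)\,\frac{\kappa_c(x,y)}{P_c(y)}=\mathsf P'(\Lambda_j,X_{-j},\tau_j)\ \mathsf P'(i\mid\Lambda_j,X_{-j},\tau_j)\ \frac{\kappa_c(x,Y_i)}{P_c(Y_i)}.$$

Under the conditioning in the middle factor, $i$ is uniform among the slots outside $B$ that carry no link. Replace this law by the uniform law on all slots outside $B$. The last factor sums to at most $1$ over $x$, so this changes the measure by at most $4q/N$. The result is exactly $\mathsf P'(\Lambda_j,X_{-j},\tau_j)\,\theta_{\tau_j}(\xi)$, which proves (7).

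The last replacement also shows that $\mathbb E|\theta_{\tau_j}|\ge\mathbb E|\kappa_c|-4q/N$. Combining this with (d), (10) and Fact 2 gives (8). ∎

### 4.4 All sites

*Proof of Theorem 3.3.* Suppose the cost is less than $10^{-4}pNm\ln q$. By Lemma 4.1, it suffices to construct an insertion scheme.

We first note that (7) extends to larger views. The tuple $(\Lambda_j,X_{-j},\tau_j)$ determines $\Lambda$, all transcripts and the output. The variables $B_{j'}$ for $j'\ne j$ are generated from $(Y,X_{-j})$ by the same rule in both experiments. Applying a common random map cannot increase $\ell_1$ distance. So (7) remains true with $(\Lambda,\tau)$ in place of $(\Lambda_j,X_{-j},\tau_j)$, for either view $\tau$ defined below.

**Case 1: $p\le q^{1/8}$.** Choose a site $j$ with $\mathbb E_{\mathsf P}|\Pi_j|\le10^{-4}Nm\ln q$. Let $\tau$ consist of $\tau_j$, the output, and the sites and types of all links outside site $j$.

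For each value of $\Gamma_{-j}$, apply Lemma 4.3 to $\mathsf P$ conditioned on that value. The independence hypothesis holds because $\Gamma_{-j}$ is then constant. Let $\theta_\tau$ be the resulting measure. Let $u_\tau$ be $p$ times the resulting function on links at site $j$, and zero on all other links. For views that cannot occur under $\mathsf P$, set both to zero.

Then $u_\tau\le pK\le q^{3/8}$. Under $\mathsf Q$, the new edge is placed at site $j$ with probability $1/p$, independently of the placed pattern $\Gamma$. This cancels the factor $p$, so averaging (7) over $\Gamma_{-j}$ gives (3). Averaging (8) gives
$$\mathbb E_{\mathsf P}|\theta_\tau|\ge1-0.0128-o(1)\ge7/8.$$

**Case 2: $p\ge q^3$.** Let $\tau$ consist of $\tau_1,\dots,\tau_p$ and the output. For each $j$, apply Lemma 4.3 to $\mathsf P$ conditioned on $\Gamma_j$ being empty. The independence hypothesis holds because $\Gamma_j$ is then constant. Call the resulting objects $u^j$ and $\theta^j$, and define
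$$u_\tau(\xi)=u^j_{\tau_j}(\xi)\ \text{ for }\xi\text{ at site }j,\qquad\theta_\tau=\frac1p\sum_j\theta^j_{\tau_j}.$$
Then $u_\tau\le K$, and $\theta_\tau$ is spread.

The event that $\Gamma_j$ is empty has probability at least $1-q/p\ge1-q^{-2}$. So conditioning on it changes $\mathsf P$ by at most $2q^{-2}$ in $\ell_1$. The same is true of $\mathsf Q$ given that $\xi$ is at site $j$. Averaging (7) over $j$, the left side of (3) is at most
$$q^{-3}+2q^{-2}(K+1)\le q^{-3/2}.$$
The conditioning at most doubles $\mathbb E|\Pi_j|$, and $\sum_j\mathbb E_{\mathsf P}|\Pi_j|\le10^{-4}pNm\ln q$. Averaging (8) over $j$ therefore gives
$$\mathbb E_{\mathsf P}|\theta_\tau|\ge1-0.0256-o(1)\ge7/8.$$

In both cases the protocol has an insertion scheme. Lemma 4.1 then contradicts $\delta_{\mathcal T}+\delta_{\mathcal F}\le1/200$. ∎
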